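\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
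\DeclareMathOperator{\str}{str}

\begin{document}

\title[A non-commutative Cheeger-M\"uller theorem]
{A Cheeger-M\"uller theorem for the non-commutative analytic torsion form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a closed oriented manifold $Z$ of odd dimension and a fiber bundle $M \to B$ with a simple tangential fiber homotopy equivalence to $B \times Z$, we identify Lott's non-commutative analytic torsion with a Chern-Simons class of the parametrized Whitehead torsion. No spectral assumption, fiber-wise Morse function or stable range is needed. We deduce that, as Lott predicted in 1996, this torsion detects the homology of the fundamental group inside the homotopy groups of $\Diff(Z)$. For aspherical $Z$ with hyperbolic or virtually nilpotent fundamental group, we show that it is a complete invariant of $\pi_i(\Diff(Z)) \otimes \bbQ$ for $1 < i \leq (\dim Z - 7)/3$.
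\end{abstract}

\maketitle

\section{Introduction}
An analytic torsion becomes a tool in topology once it is identified with a topological invariant. For the Ray-Singer torsion this is the theorem of Cheeger and M\"uller \cite{Cheeger, Muller}. For the torsion form of Bismut and Lott \cite{BL}, such identifications were obtained under various hypotheses in \cite{BG, PZZ, PY} (see \cite{Goette} for a survey). Su \cite{Su} treated the $L^2$ torsion form, assuming a fiber-wise Morse function and positive Novikov-Shubin invariants. All these results concern a trace, that is, a cyclic cocycle of degree $0$.

In this paper, we prove such a theorem for the non-commutative analytic torsion form, which pairs with cyclic cocycles of any degree. This form was introduced by Lott \cite{Lott} and carried over to transformation groupoids by So and Su \cite{SoSu}. Both works establish a transgression formula and leave open what the form computes.

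Let us recall why the form was introduced. Let $Z$ be a closed oriented aspherical manifold of odd dimension $n$, with fundamental group $\Gamma$. Farrell and Hsiang \cite{FH} conjectured, and proved in some cases, that for $1 < i \ll n$,
\begin{equation}
\label{FHformula}
\pi_i(\Diff(Z)) \otimes \bbQ \cong \bigoplus_{j \geq 1} H_{i+1-4j}(\Gamma; \bbQ).
\end{equation}
Assuming that the group cocycles of $\Gamma$ extend to a smooth sub-algebra of $C^*_r\Gamma$, Lott used a relative torsion form to define a map
\begin{equation}
\label{LottMap}
T : \pi_i(\Diff(Z)) \otimes \bbC \to \bigoplus_{j \geq 1} H_{i+1-4j}(\Gamma; \bbC).
\end{equation}
He expected its components to be non-zero for $i \ll n$, and suggested that a proof would need a direct link between his analysis and the topological machinery \cite[Section 1]{Lott}. Whether \eqref{LottMap} is an isomorphism is recorded as an open question in \cite{Rosenberg}.

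Our main result, Theorem \ref{Main}, is such a link. Let $Z$ be any closed connected oriented manifold of odd dimension, and let $h : M \to B \times Z$ be a simple tangential fiber homotopy equivalence over a closed oriented $p$-manifold. Its parametrized Whitehead torsion lifts to a map $y : B \to \Omega A(Z)$, where $A(Z)$ is Waldhausen's $K$-theory. We prove that
\begin{equation}
\label{MainFormula}
T_\varphi(h) = \pm \CS_\varphi(y)
\end{equation}
for every continuous cyclic cocycle $\varphi$ of degree $p-4, p-6, \ldots$ on a smooth algebra. The left hand side is the analytic torsion, and the right hand side is a characteristic number of the image of $y$ in the algebraic $K$-theory of $\bbZ\Gamma$. From this we obtain Theorem \ref{LottConj}: the map \eqref{LottMap} is onto for $n \geq \max(2i+7, 3i+4)$, and it is an isomorphism if $\Gamma$ is hyperbolic or virtually nilpotent and $n \geq 3i+7$.

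The usual proofs of Cheeger-M\"uller theorems isolate the small eigenvalues of a Witten Laplacian. Here the spectrum need not be discrete, and the bundle need not carry a fiber-wise Morse function. We use three other ideas. First, we deform a flat super-connection to its adjoint along a polynomial path which keeps the Laplacian fixed. A degree count then shows that the torsion is unchanged under arbitrary acyclic deformations; in the commutative case, rigidity results of this kind go back to Bismut and Goette \cite{BG}. Second, we deduce an excision property by rotating two copies of a collar into each other, a device of Bunke \cite{Bunke} and Vishik \cite{Vishik}. Third, Waldhausen's manifold model \cite{W82} shows that a bundle of $h$-cobordisms bounds after trivial handles are added. Then \eqref{MainFormula} follows from the transgression formula and Stokes' theorem. Waldhausen's model was used for topological torsion in \cite{BDW}, and the idea of determining a higher torsion from its formal properties is due to Igusa \cite{IgusaAx}.

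In Section 2, we prove the heat kernel estimates. In Section 3, we construct the torsion of a quasi-isomorphism and prove rigidity and excision. In Section 4, we review Waldhausen's theorem and the Whitehead torsion. In Section 5, we prove \eqref{MainFormula} and apply it to diffeomorphism groups. The last section lists what remains open.

\begin{nota}
We write $f_1 \lesssim f_2$ if $f_1 \leq C f_2$ for some constant $C$. Commutators are graded, and $I := [0,1]$. Manifolds, maps and families are smooth, and corners are rounded when necessary.
\end{nota}

\section{Heat operators over a Banach algebra}

\subsection{The geometric settings}
\label{Setting}
Let $\fB$ be a unital Banach $*$-algebra, continuously and densely embedded in a $C^*$-algebra $\Lambda$ and stable under the holomorphic functional calculus. Then a matrix over $\fB$ which is invertible over $\Lambda$ is invertible over $\fB$. Let $\Omega_\bullet(\fB)$ be the completed universal differential algebra. Fix a continuous closed graded trace $\varphi$ of degree $q$ on $\Omega_\bullet(\fB)$, that is, a continuous reduced cyclic cocycle. We discard all forms of non-commutative degree greater than $q$. We also fix an integer $p$ such that
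\begin{equation}
\label{Degrees}
p \geq q + 4, \quad p \equiv q \bmod 2.
\end{equation}

A $\fB$-vector bundle $\cE$ has finitely generated projective fibers. It admits a $\fB$-valued Hermitian metric, and a connection in the non-commutative direction, which is a bundle map $\nabla^\fB : \cE \to \cE \otimes_\fB \Omega_1(\fB)$ satisfying the Leibniz rule \cite[Sections 2, 4]{Lott}.

Let $B$ be a compact manifold, possibly with boundary.

\begin{dfn}
\label{Standard}
A standard complex $W$ over $B$ is a finite direct sum of degree shifts of
\begin{enumerate}[(a)]
\item Bismut bundles $\Omega(M/B; \cE)$ of fiber-wise differential forms, where $M \to B$ has closed fibers of odd dimension and $\cE$ is a flat $\fB$-vector bundle on $M$;
\item flat $\fB$-vector bundles on $B$.
\end{enumerate}
The sum $K$ of the summands of type (b) is the finite part of $W$. The exterior differentials and the flat connections define the standard flat super-connection $D^W$, which has total degree $1$ \cite[Section 3]{BL}.
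\end{dfn}

We choose horizontal distributions, vertical Riemannian metrics, Hermitian metrics and connections $\nabla^\fB$, and call these the auxiliary data. Denote the grading operator of $W$ by $N$.

\subsection{Fiber-wise operators}
A fiber $W_b$ is the space of smooth sections of a $\fB$-vector bundle over a closed manifold $Y$, whose components may have different dimensions. It has a $\fB$-valued $L^2$ inner product $\langle \, , \rangle$.

\begin{dfn}
A $\fB$-linear operator $P$ on $W_b$ has order $j$ if it has a formal adjoint $P^*$, and both are bounded from the $C^{k+j}$ norm to the $C^k$ norm for all $k$. An operator $S$ is smoothing if it has a smooth kernel. In this case $\|S\|_k$ denotes the supremum of the derivatives of the kernel of order at most $k$ in each variable.
\end{dfn}

For families we require that $P$ and $P^*$ preserve smooth sections over the parameter space, and that the bounds are locally uniform. If $P$ has order $0$, then
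\begin{equation}
\label{Ideal}
\|PS\|_k \lesssim \|P\|_{C^k \to C^k} \|S\|_k, \quad
\|SP\|_k \lesssim \|P^*\|_{C^k \to C^k} \|S\|_k .
\end{equation}

Let $d_0$ be the differential of $W_b$ and $\Delta_0$ its Laplacian. Consider $d = d_0 + P$, where $P$ has order $0$ and degree $1$, and $d^2 = 0$. Put $\Delta := dd^* + d^*d$.

\begin{lem}
\label{Heat}
The heat operator $e^{-s\Delta}$ exists and is bounded in every $C^k$ norm, uniformly for $0 \leq s \leq 1$. For $s > 0$ it is smoothing, and its kernel depends smoothly on parameters.
\end{lem}
\begin{proof}
The parametrix construction of \cite[Chapter 2]{BGV} applies to generalized Laplacians with coefficients in a Banach algebra (cf. \cite[Section 6]{Lott}). For $0 < s \leq 1$ and $j = 0, 1$ it gives
$$ \|e^{-s\Delta_0}\|_{C^k \to C^{k+j}} \lesssim s^{-j/2}, \quad \|e^{-s\Delta_0}\|_k \lesssim s^{-\nu_k} $$
for some $\nu_k$. The operator $Q := \Delta - \Delta_0$ has order $1$. Define
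$$ e^{-s\Delta} := \sum_{m \geq 0} (-1)^m \int_{s_0 + \cdots + s_m = s} e^{-s_0\Delta_0} Q e^{-s_1\Delta_0} \cdots Q e^{-s_m\Delta_0}. $$
Each $Qe^{-s_i\Delta_0}$ has norm $O(s_i^{-1/2})$ on $C^k$. Hence the $m$-th term has norm at most $C^{m+1}/\sqrt{m!}$.

At each point of the simplex some $s_i$ is at least $s/(m+1)$. For fixed $s$, this heat factor together with the adjacent factors $Q$ has $\|\cdot\|_k$ norm bounded by a power of $m+1$. Applying \eqref{Ideal} to the other factors, one sees that the series converges in every norm $\|\cdot\|_k$. Smoothness in parameters follows from Duhamel's formula.
\end{proof}

A solution $x_s$ of the heat equation satisfies
\begin{equation}
\label{Energy}
\partial_s \langle x_s, x_s \rangle = -2 \langle (d + d^*) x_s, (d + d^*) x_s \rangle
= -2 \langle d x_s, d x_s \rangle - 2 \langle d^* x_s, d^* x_s \rangle .
\end{equation}
Hence solutions are unique. It follows that $e^{-s\Delta}$ is a self-adjoint semigroup of $L^2$ contractions which commutes with $d$ and $d^*$.

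\subsection{The large time estimate}

\begin{lem}
\label{Decay}
Suppose that the complexes $(W_b, d)$ are exact. Then $\|e^{-s\Delta}\|_k$ decays exponentially as $s \to \infty$, locally uniformly in the parameters. The same holds for all derivatives in the parameters.
\end{lem}
\begin{proof}
Put $R := e^{-\Delta}$. Under left multiplication by $d$, the smoothing operators form a direct summand of finitely many copies of $C^\infty(Y) \widehat\otimes W_b$. This complex is exact, since $C^\infty(Y)$ is a nuclear Fr\'echet space. By descending induction on the degree, one therefore solves $dG = R - Gd$ with $G$ smoothing.

Let $x_s = e^{-s\Delta}x$. Applying \eqref{Energy} to the solution $(d + d^*)x_s$, we see that $\langle (d + d^*)x_s, (d + d^*)x_s \rangle$ decreases. Integrating \eqref{Energy} then shows that $de^{-s\Delta}$ and $d^*e^{-s\Delta}$ have $L^2$ operator norm at most $(2s)^{-1/2}$. Hence
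$$ \|e^{-(2s+1)\Delta}\|_{L^2} = \|e^{-s\Delta}(dG + Gd)e^{-s\Delta}\|_{L^2} \lesssim s^{-1/2}. $$
So $R$ has spectral radius less than $1$ on the Hilbert $\Lambda$-module completion of $W_b$.

We claim that the same is true in the Banach algebra obtained by completing the smoothing operators in $\|\cdot\|_k$ and adjoining a unit. Let $|\lambda| \leq 1$. Write $\lambda R = R' + ab^*$, where $a, b : \fB^m \to W_b$ and $\|R'\|_k$ is so small that $1 - R'$ is invertible in that algebra. Since $1 - \lambda R$ is invertible on the Hilbert module, the matrix $1 - b^*(1 - R')^{-1}a$ is invertible over $\Lambda$, hence over $\fB$. Thus $1 - \lambda R$ is invertible in the Banach algebra, and the claim follows.

Consequently $\|R^m\|_k$ is as small as we like for some $m$, and it stays small for nearby parameters. The semigroup property, Lemma \ref{Heat} and the Leibniz rule finish the proof.
\end{proof}

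Now let $\bbD$ be a super-connection over a parameter manifold, containing the term $\nabla^\fB$, with $\bbD^2 = t\Delta + \cR$. Assume that $\cR$ has positive form degree and coefficients of finite order. Here operators are extended linearly to $\Omega_\bullet(\fB)$-valued sections; this preserves equicontinuity, again because $C^\infty(Y)$ is nuclear. Duhamel's expansion
\begin{equation}
\label{Duhamel}
e^{-\bbD^2} := \sum_m (-1)^m \int_{s_0 + \cdots + s_m = 1} e^{-s_0 t\Delta} \cR e^{-s_1 t\Delta} \cdots \cR e^{-s_m t\Delta}
\end{equation}
is a finite sum. In each integrand some $s_i$ is at least $1/(m+1)$, so $e^{-\bbD^2}$ is smoothing. Define
$$ \Ch(\bbD) := \varphi\big(\str e^{-\bbD^2}\big). $$
This is a complex valued form, with components in degrees congruent to $q$ modulo $2$. It is closed by the Bianchi identity, since $\varphi$ is a closed trace. Applying Lemma \ref{Decay} to the same factor of \eqref{Duhamel}, one gets:

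\begin{cor}
\label{ChDecay}
Suppose that the complexes $(W_b, d)$ are exact and independent of $t$, and that $\cR$ is a Laurent polynomial in $t^{1/2}$. Then $\Ch(\bbD)$ and its derivatives decay exponentially as $t \to \infty$.
\end{cor}

\section{The non-commutative torsion form of a quasi-isomorphism}

\subsection{The Chern-Simons form}
Let $D = \sum_k D_{[k]}$ be a $\fB$-linear super-connection of total degree $1$ on $W$, so that $D_{[k]}$ has form degree $k$ and degree $1-k$ in $W$. Assume that $D_{[0]} = t^{1/2}d$, with $d$ as in Section 2. Let $D'$ be the adjoint super-connection \cite[Section 1]{BL}. On the product of the base with $I \ni r$, define
\begin{equation}
\label{PolyPath}
\bbD := \sum_k \big( r^k D_{[k]} + (1-r)^k D'_{[k]} \big) + \nabla^\fB + dr\,(\partial_r + 2N).
\end{equation}
The form degree $0$ part of $\bbD^2$ is $t\Delta$ for all $r$, including $r = 0, 1$.

\begin{dfn}
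The Chern-Simons form of $D$ is $\CS(D) := \int_0^1 \iota_{\partial_r} \Ch(\bbD) \, dr$.
\end{dfn}

\begin{lem}
\label{Count}
Suppose that $D^2$ lies in the ideal generated by $j$ real one-forms. Then the restrictions of $\Ch(\bbD)$ to $r = 0$ and $r = 1$ vanish in degrees greater than $q + 2j$. Hence $\CS(D)$ is closed in degrees at least $q + 2j$.
\end{lem}
\begin{proof}
At $r = 1$ one has $\bbD = D + D'_{[0]} + \nabla^\fB$, and
$$ \bbD^2 = [D, D'_{[0]}] + D^2 + [D, \nabla^\fB] + (\nabla^\fB)^2 + [D'_{[0]}, \nabla^\fB]. $$
Define the weight of a term to be its commutative form degree plus its degree in $W$. The five terms have weights $0, 2, 1, 0, -1$, and non-commutative degrees $0, 0, 1, 2, 1$. A non-zero term of \eqref{Duhamel} contains at most $j$ factors $D^2$. If it has non-commutative degree $q$, its weight is therefore at most $q + 2j$. Only terms of degree $0$ in $W$ have non-zero super-trace, which proves the claim at $r = 1$. At $r = 0$ one exchanges $D$ and $D'$ and reverses the grading of $W$. The last statement follows from Stokes' theorem.
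\end{proof}

\begin{exam}
\label{FlatCS}
For a flat $\fB$-vector bundle $(K, \nabla)$, one has $\bbD = r\nabla + (1-r)\nabla' + \nabla^\fB + dr\,\partial_r$. Up to normalization, $\CS(K) := \CS(\nabla)$ is the Chern-Simons form of \cite[Section 4]{Lott}, paired with $\varphi$. In degree $p+1$ it is closed, and so its class does not depend on the auxiliary data. Placing $K$ in degree $m$ multiplies the form by $(-1)^m$. The metric identifies the anti-dual of $K$ with $(K, \nabla')$. The substitution $r \mapsto 1-r$ shows that its Chern-Simons form is $-\CS(K)$.
\end{exam}

\subsection{The torsion form and the transgression formula}

\begin{dfn}
An acyclic path on $W$ is a smooth family $D(t)$, $t > 0$, of flat super-connections of total degree $1$, such that $D(t) - D^W$ has coefficients of order $0$ and vanishes for small $t$, and such that for large $t$, $D(t)$ is constant and its fiber complexes are exact.
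\end{dfn}

Given an acyclic path, consider on $B \times (0, \infty)$ the rescaled super-connection
$$ \widetilde D := t^{N/2}\big(D(t) + dt\,\partial_t\big)t^{-N/2}
= \sum_k t^{\frac{1-k}{2}} D_{[k]}(t) + dt\,\Big(\partial_t - \frac{N}{2t}\Big). $$
Write the degree $p+1$ component of $\CS(\widetilde D)$ as $\alpha_t + \frac{dt}{t} \wedge \beta_t$, with $\alpha_t, \beta_t$ forms on $B$. Since $\widetilde D^2$ is divisible by $dt$, Lemma \ref{Count} gives
\begin{equation}
\label{Variation}
t\partial_t \alpha_t = d_B \beta_t .
\end{equation}
By Corollary \ref{ChDecay}, both forms decay exponentially as $t \to \infty$.

\begin{lem}
\label{Small}
There is a form $\beta_0$ such that, as $t \to 0$, the forms $\alpha_t - \CS(K)^{[p+1]}$ and $\beta_t - \beta_0$ have asymptotic expansions in the powers $t^a$, $a \in \frac12 + \bbZ$. These expansions may be differentiated along $B$.
\end{lem}
\begin{proof}
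For small $t$ the super-connection is a direct sum. The finite part contributes $\CS(K)^{[p+1]}$ to $\alpha_t$, and a constant form to $\beta_t$.

Consider a Bismut bundle whose fibers have dimension $n$. Count $dr$, $dt/t$ and the non-commutative degree in the total form degree. The component of $\bbD^2$ of total degree $m$ is then $t^{1 - m/2}$ times its value at $t = 1$. Hence the component of $\str e^{-\bbD^2}$ of degree $m$ is $t^{-m/2}$ times that of $\str e^{-tH}$, where $H := \bbD^2|_{t=1}$ is a generalized Laplacian. The latter super-trace has an expansion in the powers $t^{j - n/2}$, $j = 0, 1, \ldots$, which is smooth in parameters \cite[Chapters 2, 9]{BGV}. In our case $m = p + q + 2$ is even and $n$ is odd.
\end{proof}

\begin{dfn}
The torsion form $\cT \in \Omega^p(B)$ of an acyclic path is the constant term in the expansion of $\int_\varepsilon^\infty \beta_t \frac{dt}{t}$ in powers of $\varepsilon$ and $\log \varepsilon$, as $\varepsilon \to 0$.
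\end{dfn}

Integrating \eqref{Variation} from $\varepsilon$ to $\infty$ and taking constant terms, one gets the transgression formula
\begin{equation}
\label{Transgression}
d_B \cT = -\CS(K)^{[p+1]}.
\end{equation}

\begin{lem}
\label{Rigid}
Let $B$ be closed and oriented, of dimension $p$. Let $D(t, \theta)$, $\theta \in I$, be a smooth family of acyclic paths, with the conditions for small and large $t$ holding uniformly. Then $\int_B \cT$ is independent of $\theta$. The auxiliary data may also depend on $\theta$, except those on $K$.
\end{lem}
\begin{proof}
Repeat the construction over $B \times I$ with $D(t, \theta) + d\theta\,\partial_\theta$. Now $\widetilde D^2$ lies in the ideal generated by $dt$ and $d\theta$. By Lemma \ref{Count} and \eqref{Degrees}, Equation \eqref{Variation} still holds. Corollary \ref{ChDecay} and Lemma \ref{Small} do not use flatness in the base directions. Hence \eqref{Transgression} holds on $B \times I$. Its right hand side is a $(p+1)$-form pulled back from $B$, and so vanishes. The lemma follows from Stokes' theorem.
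\end{proof}

\subsection{Mapping cones}
A morphism $f : W_0 \to W_1$ of standard complexes is a map $\Omega(B; W_0) \to \Omega(B; W_1)$ of total degree $0$ which is linear over $\Omega(B)$ and $\fB$, has coefficients of order $0$, and intertwines the standard super-connections. It is a quasi-isomorphism if it induces an isomorphism on the cohomology of every fiber.

\begin{dfn}
Let $f$ be a quasi-isomorphism, and let $\rho(t)$ be $0$ for small $t$ and $1$ for large $t$. Define $\cT(f)$ to be the torsion form of the acyclic path
$$ D(t) := \begin{pmatrix} -D^{W_0} & 0 \\ \rho(t) f & D^{W_1} \end{pmatrix} \quad \text{on } W_0[1] \oplus W_1. $$
If $B$ is closed and oriented, of dimension $p$, put $T(f) := \int_B \cT(f)$.
\end{dfn}

By Lemma \ref{Rigid}, $T(f)$ does not depend on $\rho$, nor on the auxiliary data of the Bismut bundles. It is additive under direct sums. It vanishes if everything is pulled back from a point.

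\begin{lem}
\label{Formal}
The number $T(f)$ has the following properties.
\begin{enumerate}[\upshape (i)]
\item It depends on $f$ only through the maps induced on the cohomology of the fibers.
\item $T(\pm\id) = 0$, and $T(gf) = T(g) + T(f)$.
\item If the finite parts vanish and $l$ is even, then $T(f \otimes \id_{\Omega(S^l)}) = 2T(f)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), apply Lemma \ref{Rigid} to the quasi-isomorphisms $(1 - \theta)f_0 + \theta f_1$.

Let $V$ be either $\Omega(S^l)$ or the complex $\bbC \to \bbC$ with differential $\pm\rho(t)$. Formula \eqref{PolyPath} is compatible with tensor products, so that
$$ \Ch(\bbD_{W \otimes V}) = \Ch(\bbD_W) \wedge \big(\chi(V) + a(t, r)\,dt\,dr\big) $$
for some function $a$. Integrate over $B$. The degree $0$ part of the closed form $\int_B \Ch(\bbD_W)$ is a constant. It vanishes, by Lemma \ref{Count} with $j = 0$ at $r = 1$ and fixed $t$. Therefore tensoring with $V$ multiplies $\int_B \beta_t$ by $\chi(V)$ for every $t$, whether or not $W$ is acyclic. The first choice of $V$ gives (iii), and the second gives $T(\pm\id) = 0$.

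Finally, let $f : W_0 \to W_1$ and $g : W_1 \to W_2$. Apply Lemma \ref{Rigid} to
$$ \begin{pmatrix} 1 & 0 \\ 0 & g \end{pmatrix}
\begin{pmatrix} \cos\theta & -\sin\theta \\ \sin\theta & \cos\theta \end{pmatrix}
\begin{pmatrix} f & 0 \\ 0 & 1 \end{pmatrix} : W_0 \oplus W_1 \to W_1 \oplus W_2 . $$
The torsion is $T(f) + T(g)$ at $\theta = 0$, and $T(gf) + T(-\id)$ at $\theta = \pi/2$.
\end{proof}

Let $h : M_1 \to M_0$ be a map of bundles over $B$ with closed fibers of odd dimension, and let $\cE$ be a flat $\fB$-vector bundle on $M_0$. Suppose that $h^*$ is an isomorphism on the cohomology of the fibers with coefficients in $\cE$. Let $D$ be the standard super-connection of $\Omega(M_0/B; \cE)$, and put
\begin{equation}
\label{Smoothing}
R := \exp\big(-[D, D'_{[0]}]\big).
\end{equation}
This is a smoothing morphism with form degree $0$ part $e^{-\Delta_0}$. Hence $h^*R$ is a smoothing quasi-isomorphism which induces the same maps as $h^*$.

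\begin{dfn}
\label{TorsionDfn}
The analytic torsion of $h$ is $T_\varphi(h) = T(h) := T(h^*R)$.
\end{dfn}

By \eqref{Transgression} the form $\cT(h^*R)$ is closed over any base. So $T(h)$ is invariant under oriented bordism of families.

\begin{rem}
\label{Compare}
Up to normalization, $T_\varphi(h)$ is Lott's relative torsion \cite[Sections 6, 7]{Lott}, paired with $\varphi$. He uses the linear path $r\widetilde D + (1-r)\widetilde D' + \nabla^\fB + dr\,\partial_r$. The substitution $t \mapsto t/(r(1-r))$, followed by conjugation with $((1-r)/r)^{N/2}$, turns this path into \eqref{PolyPath}. By the local index theorem \cite[Proposition 25]{Lott} the integral converges at $t = 0$, so the constant term is the integral itself.

The only remaining difference is that the substitution replaces $\rho(t)$ by $\rho(t/(r(1-r)))$. To see that this does not matter, regard $\rho$ as a further parameter. By Stokes' theorem, the difference is the limit of integrals of $\Ch(\bbD)$ over regions of the slices $r = \varepsilon$ and $r = 1 - \varepsilon$ on which $\varepsilon \lesssim t \lesssim 1$. On the first slice, conjugation with $t^{N/2}$ turns $\bbD$ into
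$$ \sum_k \big(r^k t^{1-k} D_{[k]} + (1-r)^k D'_{[k]}\big) + \nabla^\fB + d\rho\,\partial_\rho + \frac{dt}{t}(t\partial_t - rN). $$
This differs by $O(\varepsilon)$ from its value at $r = 0$, where the degree $p+2$ part of $\Ch(\bbD)$ vanishes by Lemma \ref{Count}. Every term containing $d\rho$ contains the smoothing factor $h^*R$ or its adjoint, so its trace stays bounded as $t \to 0$. The integral is therefore $O(\varepsilon |\log \varepsilon|)$. The second slice is similar.
\end{rem}

\subsection{Excision}
Let $h$ be as in Definition \ref{TorsionDfn}. Suppose that $M_i = U_i \cup (B \times V)$, glued along $B \times \partial V$, for some compact manifold $V$. Suppose also that $h$ is the identity on a neighborhood of $B \times V$, and maps no other point into this neighborhood. Replacing $V$ by a compact manifold $V^\sharp$ with the same boundary, one obtains $h^\sharp : M_1^\sharp \to M_0^\sharp$. Equip $M_0^\sharp$ with any flat $\fB$-vector bundle which agrees with $\cE$ on $U_0$.

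\begin{lem}
\label{Excision}
One has $T(h^\sharp) = T(h)$.
\end{lem}
\begin{proof}
By the Mayer-Vietoris sequence, $h : U_1 \to U_0$ induces isomorphisms on the cohomology of the fibers. Let $C = B \times \partial V \times (0,1) \subset U_i$ be a collar inside the given neighborhood. Choose the auxiliary data of the four bundles to agree on their common pieces. Omitting the coefficients, put
$$ W_0 := \Omega(M_0/B) \oplus \Omega(M_0^\sharp/B), \quad W_1 := \Omega(M_1/B) \oplus \Omega(M_0^\sharp/B). $$
Over $C$, a section of $W_i$ is a pair of forms on $C$. Let $J(\omega, \omega') := (-\omega', \omega)$. Let $\gamma$ be a function of the collar coordinate which is $0$ near $V$ and $\pi/2$ near the other end. Then
$$ D_{i, \theta} := D^{W_i} + \theta\, d\gamma \wedge J, \quad \theta \in I, $$
are flat super-connections, perturbed by terms of order $0$, and $h^* \oplus \id$ intertwines $D_{0,\theta}$ with $D_{1,\theta}$.

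Cover the fibers by the part on the $U$ side and the part on the $V$ side, overlapping in $C$. On either part, and on $C$, the perturbation is removed by a gauge transformation $e^{\theta(\gamma - c)J}$ with $c$ constant, which commutes with $h^* \oplus \id$. By the Mayer-Vietoris sequence again, $h^* \oplus \id$ induces isomorphisms on the cohomology of the fibers for every $\theta$. Compose it with the operator \eqref{Smoothing} formed from $D_{0,\theta}$, and take mapping cones as before.

We obtain a family of paths which start from $D_{i,\theta}$ in place of $D^{W_i}$. Regard the two copies of $C$ as one copy with doubled coefficients. For small $t$ the curvature of \eqref{PolyPath}, with its $d\theta$ terms, is then locally a generalized Laplacian on a manifold of odd dimension. Local parametrices patch as usual, so Lemma \ref{Small} holds, with $K = 0$. The proof of Lemma \ref{Rigid} therefore shows that $\int_B \cT$ is independent of $\theta$.

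At $\theta = 0$ it equals $T(h) + T(\id)$. At $\theta = 1$, consider the unitary map which is the identity on the $V$ side, $e^{\gamma J}$ on $C$, and $(\omega, \omega') \mapsto (-\omega', \omega)$ on the $U$ side. It identifies $(W_i, D_{i,1})$ with the standard complex $\Omega(M_0/B) \oplus \Omega(M_i^\sharp/B)$, and $h^* \oplus \id$ with $\id \oplus (h^\sharp)^*$. So the value at $\theta = 1$ is $T(\id) + T(h^\sharp)$. The lemma follows from Lemma \ref{Formal}(ii).
\end{proof}

\section{Partitions and the parametrized Whitehead torsion}
From now on, $Z$ is a closed connected oriented manifold of odd dimension $n$, and $\Gamma := \pi_1(Z)$. Fix a homomorphism from $\Gamma$ to the unitary group of $\fB$. Denote by $\cE$ the flat bundle $\widetilde Z \times_\Gamma \fB$, and also its pull-backs.

\subsection{Waldhausen's theorem}
We recall some constructions of \cite{W82}. Let $X$ be a compact connected manifold. A partition is a decomposition $X \times I = X_- \cup X_+$ along a hypersurface $F \subset X \times (0,1)$, called the frontier. One requires $X \times 0 \subset X_-$, $X \times 1 \subset X_+$, and $F = X \times \frac12$ near $\partial X \times I$.

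Let $H(X)$ be the component of the trivial partition in the space of partitions. It is a classifying space for the concordance group of $X$. Let $\cP^m_k(X)$ be the component in which $X_-$ is obtained from a collar by attaching $k$ trivial $m$-handles. If $\partial X \neq \emptyset$, one attaches such handles over a fixed disc near the boundary, where all partitions are standard. This gives maps $H(X) \to \cP^m_k(X) \to \cP^m_{k+1}(X)$.

There are also the lower and upper stabilizations
$$ \sigma : \cP^m_k(X) \to \cP^m_k(X \times I), \quad \bar\sigma : \cP^m_k(X) \to \cP^{m+1}_k(X \times I). $$
Up to diffeomorphism, they multiply $X_-$ and $X_+$ respectively by $I$. On $H(X)$ they are negatives of each other \cite{W82, Vogell}, so that $\bar\sigma^2 \simeq \sigma^2$. Let $\cH(Z)$ and $\cP(Z)$ be the direct limits of $H(Z \times I^l)$ and $\cP^m_k(Z \times I^l)$ over all these maps. We only use the stages with $m$ even. The space $\cH(Z)$ is the base component of the stable $h$-cobordism space.

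Over $\cP^m_k(X)$ the homology groups of the universal covers form a local system
$$ L := H_m(\widetilde X_-, \widetilde X \times 0; \bbZ) $$
of free $\bbZ\Gamma$-modules. The handles trivialize $L$ over $H(X)$. We write $A(Z)$ for the base component of Waldhausen's $K$-theory space, and ${}^+$ for the plus construction.

\begin{thm}
\label{Waldhausen}
{\upshape (\cite[Theorems 1, 2]{W82}; see also \cite{WJR}.)}
There is a map of pairs $w : (\cP(Z)^+, \cH(Z)) \to (A(Z), *)$ which identifies $\cH(Z)$ with the base component of the homotopy fiber of $\cP(Z)^+ \to A(Z)$. The latter map has a left homotopy inverse. The composite of $w$ with the linearization $A(Z) \to BGL(\bbZ\Gamma)^+$ classifies $L$, with its trivialization over $\cH(Z)$.
\end{thm}

In particular, the connecting map $\delta : \Omega_0 A(Z) \to \cH(Z)$, defined on the base component of the loop space, has a section up to homotopy.

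By Example \ref{FlatCS}, the assignment $L \mapsto [\CS(L \otimes_{\bbZ\Gamma} \fB)]$ is an additive characteristic class of local systems of free $\bbZ\Gamma$-modules. It defines a primitive class
$$ \CS_\varphi \in H^{p+1}(BGL(\bbZ\Gamma); \bbC) = H^{p+1}(BGL(\bbZ\Gamma)^+; \bbC), $$
which we pull back to $A(Z)$.

\begin{dfn}
Let $B$ be closed and oriented, of dimension $p$. For $y : B \to \Omega_0 A(Z)$, define $\CS_\varphi(y)$ to be the value of $\CS_\varphi$ on the adjoint map $B \times S^1 \to A(Z)$.
\end{dfn}

\subsection{The Whitehead torsion}
Let $M \to B$ have closed fibers and let $h : M \to B \times Z$ be a fiber homotopy equivalence. We call $h$ simple if it is a simple homotopy equivalence on each fiber. We call it tangential if the vertical tangent bundle of $M$ is stably isomorphic to $h^*TZ$. We use the geometric description of the parametrized Whitehead torsion (cf. \cite{WW, Steimle}).

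\begin{dfn}
\label{WhDfn}
A map $B \to \cH(Z)$ is a Whitehead torsion of $h$ if it is represented by a family $x : B \to H(Z \times I^l)$ with the following property. The bundle of lower parts $X_-$ is isomorphic to $M \times I^{l+1}$, in such a way that the projection to $B \times Z$ is fiber homotopic to $h$.
\end{dfn}

This property is preserved by $\sigma$. We will not need the uniqueness of the torsion. Its existence is standard:

\begin{lem}
\label{WhExists}
If $h$ is simple and tangential, it has a Whitehead torsion.
\end{lem}
\begin{proof}
For large $l$, a homotopy inverse of $h$ is homotopic to a fiber-wise embedding of $B \times Z$ in the interior of $M \times I^{l+1}$. Its normal bundle is trivial since $h$ is tangential. The complement of a tubular neighborhood is a bundle of $h$-cobordisms on $Z \times S^l$. Each of them is trivial since $h$ is simple. So the complement is classified by a map $B \to H(Z \times S^l)$. For large $l$ the inclusion $H(Z \times I^l) \to H(Z \times S^l)$ is as highly connected as we like \cite{Hatcher, Igusa}. A compression of the classifying map into $H(Z \times I^l)$ has the required property.
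\end{proof}

\subsection{The cohomology of the frontier}
Let $l$ be even. Embed $I^l$ in $S^l$, and extend every partition trivially from $Z \times I^l$ to
$$ X := Z \times S^l. $$
The frontiers are then closed manifolds of odd dimension $e := n + l$. For a family $x$ of partitions over $B$, denote by $F_x \to B$ the bundle of frontiers and by $h_x : F_x \to B \times X$ the projection. If $x$ takes values in $H(Z \times I^l)$, then $h_x$ is a fiber homotopy equivalence.

\begin{lem}
\label{Frontier}
Let $x : B \to \cP^m_k(Z \times I^l)$ with $3 \leq m \leq e - 3$. Let $K$ be the sum of the flat bundles
$$ K_- := H^m(X_-, X \times 0; \cE), \quad K_+ := H^{e-m}(X_+, X \times 1; \cE), $$
placed in degrees $m$ and $e - m$. Then $K_+ \cong L \otimes_{\bbZ\Gamma} \fB$, and $K_-$ is the anti-dual of $K_+$. Moreover, there is a quasi-isomorphism
$$ f : \Omega(B \times X/B; \cE) \oplus K \to \Omega(F_x/B; \cE) $$
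which on the cohomology of the fibers is given by $h_x^*$ and by restriction.
\end{lem}
\begin{proof}
The pair $(X_-, X \times 0)$ has only $m$-cells. Since $\cE$ has a parallel Hermitian metric, $K_-$ is anti-dual to $H_m(X_-, X \times 0; \cE) = L \otimes_{\bbZ\Gamma} \fB$. With coefficients in $\cE$, Poincar\'e duality and excision give natural isomorphisms
$$ H^j(X_+, X \times 1) \cong H_{e+1-j}(X_+, F) \cong H_{e+1-j}(X \times I, X_-) \cong H_{e-j}(X_-, X \times 0). $$
This identifies $K_+$, and shows that both pairs have cohomology in a single degree. The projections to $X$ split $H^\bullet(X_\pm) = H^\bullet(X) \oplus K_\pm$. The Mayer-Vietoris sequence of $X \times I = X_- \cup X_+$ then gives
$$ H^\bullet(X) \oplus K_- \oplus K_+ \cong H^\bullet(F). $$

Now consider the total space of the pairs $(X_-, X \times 0)$, with coefficients in the flat bundle $\Hom_\fB(K_-, \cE)$. By the Leray spectral sequence, its cohomology in degree $m$ is $H^0(B; \Hom_\fB(K_-, K_-))$. Represent the identity by a closed form and restrict this form to $F_x$. Multiplication by it is a smoothing morphism from $K_-$ to $\Omega(F_x/B; \cE)$, which induces the restriction map. One treats $K_+$ in the same way, and uses $h_x^*R$ on the first summand.
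\end{proof}

\section{The Cheeger-M\"uller theorem and diffeomorphism groups}
In this section $B$ is closed and oriented, of dimension $p$. The sign $\pm$ comes from orientation conventions and depends only on $p$ and $q$.

\subsection{The comparison formula}

\begin{lem}
\label{Key}
Let $y : B \to \Omega_0 A(Z)$, let $x : B \to H(Z \times I^{l_0})$ represent $\delta y$, and put $x_l := \sigma^{l - l_0}x$. For all sufficiently large even $l$,
$$ T(h_{x_l}) = \pm 2\CS_\varphi(y). $$
\end{lem}
\begin{proof}
By Theorem \ref{Waldhausen}, $y$ lifts to a map of pairs
$$ (B \times I, B \times \partial I) \to (\cP(Z)^+, \cH(Z)) $$
which is $\delta y$ on one end and constant on the other. The plus construction induces an isomorphism on homology, hence on oriented bordism. So this map is bordant to a map
$$ \hat x : (\widehat B, \partial\widehat B) \to (\cP(Z), \cH(Z)), $$
where $\widehat B$ is a compact oriented $(p+1)$-manifold. Let $x'$ be its restriction $\partial\widehat B \to \cH(Z)$. Then $x'$ is bordant in $\cH(Z)$ to the disjoint union of $\delta y$ and a constant family.

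By compactness, $\hat x$ and this last bordism are defined at a finite stage $(k, m, l)$. We may take $m \geq 4$ even, and $l$ any sufficiently large even number. By bordism invariance,
\begin{equation}
\label{Step1}
T(h_{x_l}) = T(h_{x'}).
\end{equation}

Apply Lemma \ref{Frontier} to $\hat x$. Choose auxiliary data on $K_+ = L \otimes_{\bbZ\Gamma} \fB$ which are constant near $\partial\widehat B$, and transport them to $K_-$ as in Example \ref{FlatCS}. Since $m$ is even and $e - m$ is odd,
$$ \CS(K) = \CS(K_-) - \CS(K_+) = -2\CS(L \otimes_{\bbZ\Gamma} \fB). $$
The integral of $\CS(L \otimes_{\bbZ\Gamma} \fB)$ over $\widehat B$ is the value of $\CS_\varphi$ on the relative cycle $w\hat x$. One sees this by extending $L$ trivially to the double of $\widehat B$. By the choice of $\hat x$, this value is $\pm\CS_\varphi(y)$. The finite part of the cone of $f$ is $K[1]$. Hence \eqref{Transgression} and Stokes' theorem give
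\begin{equation}
\label{Step2}
T(f|_{\partial\widehat B}) = \int_{\widehat B} \CS(K) = \pm 2\CS_\varphi(y).
\end{equation}

It remains to remove the handles. Over $\partial\widehat B$, the frontier $F_{\hat x}$ is obtained from $F_{x'}$ by replacing a fixed disc $V \subset X$ by a fixed manifold $V^\sharp$. The partitions $x'$ are standard over a neighborhood of $V$. Let $X^\sharp$ be the result of the same replacement in $X$. By Lemma \ref{Excision}, the map $h_{x'}^\sharp : F_{\hat x}|_{\partial\widehat B} \to \partial\widehat B \times X^\sharp$ satisfies $T(h_{x'}^\sharp) = T(h_{x'})$.

Let $f_0$ be the quasi-isomorphism of Lemma \ref{Frontier} for the constant family with frontier $X^\sharp$. We take it to be pulled back from a point, so that $T(f_0) = 0$. The morphisms $f|_{\partial\widehat B}$ and $(h_{x'}^\sharp)^*R f_0$ induce the same maps on the cohomology of the fibers. On $H^\bullet(X)$ this holds because the projections to $X$ agree. On $K_\pm$ it holds because the basis classes are dual to the co-cores of the handles and to the discs which cancel them, and all of these lie over $V$. By Lemma \ref{Formal},
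$$ T(f|_{\partial\widehat B}) = T(h_{x'}^\sharp) + T(f_0) = T(h_{x'}). $$
Together with \eqref{Step1} and \eqref{Step2}, this proves the lemma.
\end{proof}

\begin{thm}
\label{Main}
Let $Z$ be a closed connected oriented manifold of odd dimension, with a homomorphism from $\pi_1(Z)$ to the unitary group of $\fB$. Let $B$ be a closed oriented $p$-manifold, and let the degree $q$ of $\varphi$ satisfy \eqref{Degrees}. Let $h : M \to B \times Z$ be a simple tangential fiber homotopy equivalence. Then there is a map $y : B \to \Omega_0 A(Z)$ such that $\delta y$ is a Whitehead torsion of $h$, and for every such $y$,
$$ T_\varphi(h) = \pm\CS_\varphi(y). $$
\end{thm}
\begin{proof}
The existence of $y$ follows from Lemma \ref{WhExists} and Theorem \ref{Waldhausen}. Represent $\delta y$ by a family $x$ as in Definition \ref{WhDfn}, with $l > n$ even and so large that Lemma \ref{Key} applies. The boundary of the lower part of a partition of $Z \times I^l \times I$ is the union of its frontier with $Z \times D^l$. Passing to boundaries therefore gives an isomorphism $F_x \cong M \times S^l$.

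We compare $h_x$ with $h \times \id_{S^l}$. Their $Z$ components are homotopic, and we use the homotopy to identify the two pull-backs of $\cE$. Since $l > n$, both maps pull back the generator of $H^l(S^l; \bbZ)$ to a generator of $H^l(M_b \times S^l; \bbZ) \cong \bbZ$. After a reflection of $S^l$ over some components of $B$, these generators agree. By the K\"unneth formula the two maps then agree on the cohomology of the fibers. Lemma \ref{Formal} gives
$$ T(h_x) = T(h \times \id_{S^l}) = 2T(h), $$
and the theorem follows from Lemma \ref{Key}.
\end{proof}

Rational homology is spanned by closed oriented manifolds. So Theorem \ref{Main} determines the class of the torsion form in $H^p(B; \bbC)$ for a base of any dimension.

\subsection{Bundles with non-zero torsion}
Denote by $\Ch_\varphi(\cE) \in H^\bullet(Z; \bbC)$ the class of $\Ch(\nabla^\cE + \nabla^\fB)$. By Lemma \ref{Count} it vanishes in degrees greater than $q$.

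\begin{lem}
\label{Realize}
Let $p = i + 1$ and $n \geq \max(2i+7, 3i+4)$. Let $z \in H_{p-4j}(Z; \bbZ)$ with $j \geq 1$. There are a bundle $M \to S^p$, a fiber homotopy equivalence $h : M \to S^p \times Z$ which is a diffeomorphism on one fiber, and a number $\lambda \neq 0$, such that
$$ T_\varphi(h) = \pm\lambda \langle \Ch_\varphi(\cE), z \rangle $$
for all $\fB$ and $\varphi$ satisfying \eqref{Degrees}.
\end{lem}
\begin{proof}
For a flat complex vector bundle $V$ and the usual trace, the degree $4j+1$ part of $\CS(V)$ is a non-zero multiple of $\tr (\nabla' - \nabla)^{4j+1}$. By Borel's theorem \cite{Borel}, this class is non-zero on $K_{4j+1}(\bbZ)$. The linearization $A(*) \to BGL(\bbZ)^+$ is a rational equivalence \cite{W78}. So there is $\xi \in \pi_{4j+1}(A(*))$ on which the class has a value $b \neq 0$.

The assembly map and $\xi$ give a map $a : Z_+ \wedge S^{4j+1} \to A(Z)$. The linearization of the assembly map is Loday's pairing \cite{Loday, W78}. On $Z \times BGL_k(\bbZ)$, after tensoring with $\fB$, this pairing classifies $\cE \otimes V - \cE^{\oplus k}$, where $V$ is the universal flat bundle. Since the metric of $\cE$ is parallel, \eqref{PolyPath} gives
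$$ \CS(\cE) = 0, \quad \CS(\cE \otimes V) = \pm\Ch(\nabla^\cE + \nabla^\fB) \wedge \CS(V). $$
The rational Hurewicz map of a suspension is onto. Hence some multiple $\mu\,(z \times [S^{4j+1}])$, $\mu \neq 0$, is spherical. Its image under $a$ is a class $y \in \pi_{p+1}(A(Z))$ with
$$ \CS_\varphi(y) = \pm\mu b \langle \Ch_\varphi(\cE), z \rangle. $$

Igusa's stability theorem \cite{Igusa} says that the stabilization of concordance spaces is $i$-connected in dimensions at least $\max(2i+7, 3i+4)$. Hence $\delta y$ is represented by a based family $x : S^p \to H(Z)$. Let $M$ be its bundle of frontiers and $h$ the projection.

Then $M \times S^l$ is the bundle of frontiers of the family $x \times S^l$ in $H(Z \times S^l)$. We use the product formula for concordances \cite{Hatcher, BuL}: stably, crossing with a closed manifold and projecting back is multiplication by its Euler characteristic. For large $l$ one has $\pi_p(H(Z \times I^l)) \cong \pi_p(H(Z \times S^l)) \cong \pi_p(\cH(Z))$. So for large even $l$, the family $x \times S^l$ is homotopic to the trivial extension of $2\sigma^l x$. By Lemmas \ref{Formal} and \ref{Key},
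$$ 2T(h) = T(h \times \id_{S^l}) = T(h_{2\sigma^l x}) = \pm 2\CS_\varphi(2y). $$
The lemma follows with $\lambda = 2\mu b$.
\end{proof}

\subsection{Aspherical manifolds}
A normalized group cocycle of $\Gamma$ defines a cyclic cocycle on $\bbC\Gamma$.

\begin{dfn}
A class $c \in H^q(\Gamma; \bbC)$ is extendable if the cyclic cocycle of some representative extends to a continuous cocycle $\varphi$ on an algebra $\fB$ as in Section \ref{Setting}, with $\bbC\Gamma \subset \fB \subset \Lambda = C^*_r\Gamma$.
\end{dfn}

This is the Banach algebra form of \cite[Hypothesis 1]{Lott}. We use three known facts. All classes of hyperbolic groups and of virtually nilpotent groups are extendable, and the higher signatures of extendable classes are homotopy invariant (see \cite[Section 6]{CM} and \cite[Section 1]{Lott}). The degree $q$ part of $\Ch_\varphi(\cE)$ is a non-zero multiple of the pull-back of $c$ to $Z$ \cite[Section 3]{Lott}.

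Now let $Z$ be aspherical, let $i \geq 2$ and $p = i + 1$, and suppose that all classes of $\Gamma$ are extendable. An element $\alpha \in \pi_i(\Diff(Z))$ defines by clutching a bundle $M_\alpha \to S^p$. Since $Z$ is aspherical, there is a fiber homotopy equivalence $h_\alpha : M_\alpha \to S^p \times Z$ which is the identity on the base fiber, and it is unique up to homotopy. By bordism invariance, $T_\varphi(h_\alpha)$ is additive in $\alpha$.

Choose a homogeneous basis $\{c_a\}$ of $\bigoplus_{j \geq 1} H^{p-4j}(\Gamma; \bbC)$, and extensions $\varphi_a$. Lott's map \eqref{LottMap} is given by
$$ \langle c_a, T(\alpha) \rangle := T_{\varphi_a}(h_\alpha). $$

\begin{thm}
\label{LottConj}
Let $Z$ be a closed oriented aspherical manifold of odd dimension $n$, such that all cohomology classes of $\Gamma = \pi_1(Z)$ are extendable. Let $i \geq 2$.
\begin{enumerate}[\upshape (i)]
\item Every $\alpha \in \pi_i(\Diff(Z))$ has a non-zero multiple for which $h_\alpha$ is simple and tangential. Thus Theorem \ref{Main} computes $T(\alpha)$, with no restriction on $i$.
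\item If $n \geq \max(2i+7, 3i+4)$, then
$$ T : \pi_i(\Diff(Z)) \otimes \bbC \to \bigoplus_{j \geq 1} H_{i+1-4j}(\Gamma; \bbC) $$
is onto.
\item If $\Gamma$ is hyperbolic or virtually nilpotent and $n \geq 3i+7$, then $T$ is an isomorphism. In particular, $\alpha$ has finite order if and only if $T(\alpha) = 0$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) The map $h_\alpha$ is simple because it is the identity on one fiber. Let $\zeta$ be the difference of the vertical tangent bundle and $h_\alpha^*TZ$. It vanishes on that fiber, so we may regard it as an element of $\widetilde{KO}(S^p \wedge Z_+)$. Replacing $\alpha$ by $k\alpha$ multiplies it by $k$. Its Hirzebruch class has the form $\mathcal L(\zeta) = 1 + s \times \eta$, where $s$ generates $H^p(S^p)$ and $\eta \in H^\bullet(Z; \bbQ)$.

The higher signatures of $S^p \times Z$ vanish, hence so do those of $M_\alpha$. This says that $\langle \mathcal L(TZ)\,\eta\,c, [Z] \rangle = 0$ for all $c \in H^\bullet(\Gamma; \bbC) = H^\bullet(Z; \bbC)$. By Poincar\'e duality $\eta = 0$. So the rational Pontryagin classes of $\zeta$ vanish, and $\zeta$ has finite order.

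(ii) For $z \in H_{p-4j}(Z; \bbZ)$, the bundle of Lemma \ref{Realize} is $M_\alpha$ for some $\alpha$. The number $\langle c_a, T(\alpha) \rangle$ vanishes if $\deg c_a < p - 4j$. If $\deg c_a = p - 4j$, it is $\langle c_a, z \rangle$ times a non-zero factor independent of $a$. Letting $z$ run through a rational basis, one obtains a block triangular matrix with invertible diagonal blocks.

(iii) These groups satisfy the Farrell-Jones conjectures in $K$-theory and $L$-theory. Hence the formula \eqref{FHformula} of Farrell and Hsiang holds for $2 \leq i \leq (n-7)/3$ (see \cite[Theorem 7.18]{Luck} and the references there). By (ii), $T$ is a surjection between vector spaces of the same finite dimension.
\end{proof}

\section{Concluding remarks}
We have identified the non-commutative analytic torsion with a characteristic class of the Whitehead torsion (Theorem \ref{Main}), and shown that it detects the groups predicted by Farrell and Hsiang (Theorem \ref{LottConj}).

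Several cases are not covered. Lemma \ref{Rigid} needs $p \geq q + 4$. This includes every component of \eqref{LottMap}, but leaves out $p = q + 2$ for general cocycles. To remove the tangential assumption from Theorem \ref{Main}, one would need Lemma \ref{Formal}(iii) for non-trivial linear sphere bundles. We have not removed the extendability assumption, without which the map \eqref{LottMap} is not known to be defined.

Finally, our group acts trivially on the base. For the transformation groupoids of \cite{SoSu}, and for foliations, a comparison along these lines would require a leaf-wise version of Theorem \ref{Waldhausen}.

\end{document}
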